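\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Ex}{{\bf E}\,}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\epsilon}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\ $\Box$\medskip}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
{\Large\bf Continuity of the integrated density of states\\[2mm] for Schr\"odinger equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}

Simon asked for a proof that the integrated density of states of a Schr\"odinger operator $-\Delta-V$ on $\R^n$ is continuous. Bourgain and Klein gave one for bounded $V$ and $n\le 3$. We settle the case $n=4$. When $n=3$ or $4$, we need only that $|V|^{n/2}$ has finite mean. The proof applies Green's identity, H\"older's inequality and a Sobolev inequality to the Laplacian conjugated by an exponential weight.

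In every dimension, we prove continuity for all but countably many multiples of a bounded potential, and for Anderson potentials with any non-constant bounded single site variable.

\medskip\noindent{\bf Mathematics Subject Classification:} Primary 35J10; Secondary 35P15, 47B80, 82B44.

\section{Introduction}

We show that the eigenvalues of a Schr\"odinger operator on a large cube cannot cluster, in numbers proportional to the volume, in a very short interval. The equation is
\begin{equation}\label{Sch}
-\Delta u-V(x)u=Eu,\qquad u\in W^{1,2}_0(D),
\end{equation}
where $D=D_L=(0,L)^n$, the potential $V$ is real, and $u$ may be complex. We write $N(V,D,I)$ for the number of eigenvalues $E$ of \eqref{Sch} in the interval $I$, counted with multiplicity. The letter $C$ denotes a constant that may change from line to line.

A jointly measurable random potential is {\it stationary} if its law is invariant under translations by $\Z^n$. Its {\it integrated density of states} is
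\begin{equation}\label{ids}
k(E)=\lim_{L\to\infty}L^{-n}\,\Ex N\big(V,D_L,(-\infty,E]\big),
\end{equation}
where $L$ runs through the integers. The limit exists by superadditivity. It is finite when $V$ is bounded. By the Cwikel-Lieb-Rozenblum (CLR) inequality, it is also finite when $n\ge3$ and
\begin{equation}\label{mom}
\Ex\int_{D_1}|V|^{n/2}dx<\infty .
\end{equation}
For ergodic potentials, $k$ agrees at its points of continuity with the usual almost sure limit; see \cite{KM}.

Problem 14 in Simon's list \cite{S1} is to prove that $k$ is continuous. This is classical for $n=1$, and for discrete operators it was proved in \cite{CS} and \cite{DS}. Bourgain and Klein \cite{BKl} proved it for bounded $V$ when $n\le3$. To our knowledge, it has not been proved for general bounded potentials in any dimension $n\ge4$. Our main result is deterministic.

\begin{Thm}\label{main}
Let $n=3$ or $4$. There are absolute constants $C$ and $J_0$ with the following property. Let $J\ge J_0$ be an odd integer, let $L\ge J^{36J}$ and $0<\eps\le\exp(-J^{43J})$. Then, for every $V\in L^{n/2}(D)$ and every $K\ge1$,
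\begin{equation}\label{count}
N\big(V,D,[-\eps,\eps]\big)\le CK^{n/2}J^{-n/4}|D|+C\int_{D\cap\{|V|>K\}}|V|^{n/2}dx .
\end{equation}
\end{Thm}

\begin{Cor}\label{cont}
Let $n=3$ or $4$, and let $V$ be stationary and satisfy \eqref{mom}. Then $k$ is continuous. If $n=4$ and $V$ is bounded, then for small $\eps$, uniformly for $E$ in a bounded set,
$$k(E+\eps)-k(E-\eps)\le C\,\frac{\log\log\log(1/\eps)}{\log\log(1/\eps)} .$$
\end{Cor}

To deduce this, apply \eqref{count} to $V+E$, take expectations and divide by $|D|$. Then let $L\to\infty$, $J\to\infty$ and $K\to\infty$, in that order. For the second statement, fix $K\ge 1+\|V\|_\infty+|E|$ and take the largest admissible $J$.

Klein and Tsang \cite{KT} extended the theorem of \cite{BKl} to singular potentials, with an exponent $r>6$ when $n=3$. Corollary \ref{cont} reaches the critical exponent $\frac n2$. No smaller exponent $r$ is possible in \eqref{mom}. Indeed, a cube can hold infinitely many disjoint wells, each with a negative eigenvalue, whose $L^r$ norms are summable (compare \cite[Proposition 2.2]{DEHL}). In that case $k(0)$ is infinite.

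\medskip
Our local estimate parallels the {\it minimal support sequence} of De Carli, Edward, Hudson and Leckband \cite{DEHL}. They chain together Sobolev's inequality, Green's identity and H\"older's inequality, and conclude that $-\Delta u=Vu$ has no nontrivial solution in $W^{1,2}_0(D)$ when $\|V\|_{n/2}$ is small. We use a similar chain for
$$P=e^{\tau\nu\cdot x}(-\Delta)e^{-\tau\nu\cdot x},\qquad |\nu|=1 .$$
Let $p$ be the symbol of $P$. Suppose that $Pv=Vv$, and let $v'$ have Fourier transform $(p/|p|)\hat v$. Then
\begin{equation}\label{model}
\int|p||\hat v|^2=\int Vv\,\ov{v'}\le\Big(\int|V||v|^2\Big)^{\frac12}\Big(\int|V||v'|^2\Big)^{\frac12}\le\frac12\int|p||\hat v|^2 ,
\end{equation}
so $v=0$. The last step is the Sobolev step. It is valid once $v$ satisfies $C\int|V|^{n/2}$ linear conditions, and for $n=3,4$ the constant $C$ does not depend on $\tau$.

We are therefore free to choose $\tau$. The part of $V$ that varies on scales much longer than $\tau$ is locally constant, and can be absorbed in $P$. The part that varies on much shorter scales has little effect for most $\nu$. By orthogonality, the remaining part is small in $L^2$ for some $\tau$. Since $\frac n2\le2$, it costs few conditions.

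The plan of bounding the dimension of a spectral subspace by imposing linear conditions comes from \cite{BKl}. There it is combined with the quantitative unique continuation estimate of Bourgain and Kenig \cite{BKe}, whose exponent $\frac43$ leads to the restriction $\frac43(n-1)<n$. Meshkov's example \cite{M} shows that this exponent is optimal for complex potentials. Theorem \ref{main} does not use unique continuation. Exponential conjugation was used by Thomas \cite{T} to exclude eigenvalues of periodic operators. The norm in \eqref{model} and the averaging over $\nu$ are borrowed from the work of Haberman and Tataru \cite{HT} on Calder\'on's problem.

\medskip
When $n\ge5$, the number of conditions in \eqref{model} grows with $\tau$, and we do not solve Simon's problem in full. We do show that any exceptions are rare. Let $k_\lambda$ be the integrated density of states for $\lambda V$.

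\begin{Thm}\label{coupling}
Let $n\ge1$, and let $V$ be bounded and stationary. For each $c>0$, a bounded subset of $\R^2$ contains only finitely many pairs $(\lambda,E)$ with
$$k_\lambda(E+)-k_\lambda(E-)\ge c .$$
Hence $k_\lambda$ is continuous on $\R$ for all but countably many $\lambda$.
\end{Thm}

The proof in \cite{CS} rests on subharmonicity in $E$. We use plurisubharmonicity in $(\lambda,E)$, together with Siu's theorem \cite{Siu}.

There are no exceptions for {\it Anderson potentials}
\begin{equation}\label{And}
V(x)=V_0(x)-\sum_{z\in\Z^n}\omega_zf(x-z).
\end{equation}
Here $V_0$ is bounded and $\Z^n$-periodic. The function $f\ge0$ is bounded, has compact support, and has a positive lower bound on some ball. The $\omega_z$ are bounded, independent, identically distributed and not constant.

\begin{Thm}\label{anderson}
Let $n\ge2$, and let $V$ be as in \eqref{And}. Then for small $\eps$, uniformly for $E$ in a bounded set,
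$$k(E+\eps)-k(E-\eps)\le C\big(\log(1/\eps)\big)^{-1/9}.$$
\end{Thm}

For $n\ge4$, continuity was known when the law of $\omega_z$ has no atoms \cite{CHK}, and for arbitrary laws in the region of localization \cite{GK}. Theorem \ref{anderson} includes Bernoulli variables at all energies. Its proof is a variant of the Wegner estimate in \cite{BKe}, with a small change of law in place of Sperner's lemma.

\medskip
Section 2 contains the proof of Theorem \ref{main}. In Section 3 we prove Theorems \ref{coupling} and \ref{anderson}. Several lemmas of a routine nature are deferred to an appendix.

\section{Dimensions three and four}

In this section $n=3$ or $4$, and all constants $C$ are absolute. The Fourier transform is unitary, and functions on a cube are extended by zero. For $\tau\ge2$, $|\nu|=1$ and $c\in[-1,1]$, let
\begin{equation}\label{P}
P=-\Delta+2\tau\nu\cdot\nabla-\tau^2-c,\qquad p(\xi)=|\xi|^2-\tau^2-c+2i\tau\nu\cdot\xi .
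\end{equation}
We fix an odd integer $J\ge2^{20}$, and define an equivalent norm on $W^{1,2}(\R^n)$ by
$$\|v\|_*^2=\int\big(|p(\xi)|+J^{-1/2}\big)|\hat v(\xi)|^2d\xi .$$
Note that $\|v\|_2\le J^{1/4}\|v\|_*$.

\subsection{A Sobolev inequality for the conjugated Laplacian}

\begin{Lemma}\label{sob}
For every $a>0$,
\begin{equation}\label{level}
|\{\xi:\ |p(\xi)|\le a\}|\le Ca^{n/2}.
\end{equation}
If $0\le W\in L^{n/2}(\R^n)$, there is a subspace of $W^{1,2}(\R^n)$, of codimension at most $C\int W^{n/2}$, on which
\begin{equation}\label{sobW}
\int W|v|^2dx\le\frac18\|v\|_*^2 .
\end{equation}
\end{Lemma}

\pf If $a\ge\tau^2/4$, then $|p|\le a$ implies $|\xi|^2\le Ca$, and \eqref{level} follows.

Let $a<\tau^2/4$, and write $\xi=(\xi_1,\xi')$ with $\xi_1=\nu\cdot\xi$. If $|p|\le a$, then $|\xi_1|\le a/(2\tau)$. For fixed $\xi_1$, the number $|\xi'|^2$ lies in a subinterval of $[0,2\tau^2]$ of length $2a$. Such $\xi'$ fill a set of measure at most $Ca\tau^{n-3}$. So the measure in \eqref{level} is at most $Ca^2\tau^{n-4}$, which is at most $Ca^{n/2}$ because $n\le4$.

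Cwikel's theorem (\cite{Cw}, or \cite[Theorem 4.2]{S2}) states that, for $2<q<\infty$, the $m$-th singular value of $f(x)g(-i\nabla)$ is at most $C_{q,n}m^{-1/q}\|f\|_q\|g\|_{q,\infty}$. Take $q=n$, $f=W^{1/2}$ and $g=(|p|+J^{-1/2})^{-1/2}$. By \eqref{level}, $\|g\|_{n,\infty}\le C$. So at most $C\int W^{n/2}$ singular values exceed $8^{-1/2}$. Since $g(-i\nabla)$ maps $L^2$ isometrically onto $W^{1,2}$ with the norm $\|\cdot\|_*$, this proves \eqref{sobW}. \eop

\subsection{The local estimate on one cube}

\begin{Lemma}\label{local}
Let $Q$ be a cube. Let $F$ and $G$ vanish outside $Q$, with $|F|\le2$ and $G\in L^{n/2}$. There is a subspace of $W^{1,2}_0(Q)$, of codimension at most
\begin{equation}\label{codim}
CJ^{-n/4}|Q|+C\int|G|^{n/2}dx+CJ^3\int_{|\nu\cdot\eta|\le J/\tau}|\hat F(\eta)|^2d\eta ,
\end{equation}
with the following property. If $v$ is in this subspace, and $(P-F-G)v=f\in L^2$ in the sense of distributions on $\R^n$, then
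$$\|v\|_2^2\le4J\|f\|_2^2 .$$
\end{Lemma}

\pf Let $v'$ have Fourier transform $(p/|p|)\hat v$. Then $\|v'\|_*=\|v\|_*$ and $\|v'\|_2=\|v\|_2$. We require that both $v$ and $v'$ lie in the subspace of Lemma \ref{sob} for $W=J^{-1/2}{\bf 1}_Q+|G|$. This accounts for the first two terms in \eqref{codim}. By H\"older's inequality, it gives
\begin{equation}\label{Gpart}
J^{-1/2}\|v\|_2^2\le\frac18\|v\|_*^2,\qquad\Big|\int Gv\,\ov{v'}\Big|\le\frac18\|v\|_*^2 .
\end{equation}

Let $\Pi$ be the Fourier projection onto $S=\{|p|\le J\}$. In Fourier variables, $\Pi F\Pi$ has the kernel $(2\pi)^{-n/2}\hat F(\xi-\zeta)$ on $S\times S$. On this set $|\nu\cdot(\xi-\zeta)|\le J/\tau$. Also $|S|\le CJ^2$, by \eqref{level}. So the Hilbert-Schmidt norm satisfies
$$\|\Pi F\Pi\|_{HS}^2\le CJ^2\int_{|\nu\cdot\eta|\le J/\tau}|\hat F|^2d\eta .$$
At most $64J\|\Pi F\Pi\|_{HS}^2$ singular values exceed $J^{-1/2}/8$. Thus, at the cost of the last term in \eqref{codim}, we may require that $\|\Pi F\Pi v\|_2\le\frac18J^{-1/2}\|v\|_2$. Now write
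$$\langle Fv,v'\rangle=\langle\Pi F\Pi v,v'\rangle+\langle F(1-\Pi)v,\Pi v'\rangle+\langle Fv,(1-\Pi)v'\rangle .$$
The norms $\|(1-\Pi)v\|_2$ and $\|(1-\Pi)v'\|_2$ are at most $J^{-1/2}\|v\|_*$. Hence
\begin{equation}\label{Fpart}
\Big|\int Fv\,\ov{v'}\Big|\le\Big(\frac18+4J^{-1/4}\Big)\|v\|_*^2\le\frac14\|v\|_*^2 .
\end{equation}

By Sobolev's inequality, $Gv\in L^{2n/(n+2)}$. So the equation holds in the dual of $W^{1,2}(\R^n)$, and we may test it with $v'$. Using \eqref{Gpart} and \eqref{Fpart},
\begin{align*}
\|v\|_*^2&=J^{-1/2}\|v\|_2^2+\langle Pv,v'\rangle\\
&=J^{-1/2}\|v\|_2^2+\int(Fv+Gv+f)\,\ov{v'}\,dx\\
&\le\frac12\|v\|_*^2+\|f\|_2\|v\|_2 .
\end{align*}
Therefore $J^{-1/2}\|v\|_2^2\le\|v\|_*^2\le2\|f\|_2\|v\|_2$. \eop

\subsection{Completion of the proof of Theorem \ref{main}}

We may assume $K=1$, after replacing $V(x)$ by $K^{-1}V(x/\sqrt K)$ and $L$ by $L\sqrt K$. Let
$$V_1=V{\bf 1}_{\{|V|\le1\}},\qquad V_2=V-V_1,\qquad M=J^{-n/4}|D|+\int|V_2|^{n/2}dx .$$
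Let ${\cal E}$ be the span of the eigenfunctions with eigenvalues in $[-\eps,\eps]$. We will impose at most $CM$ linear conditions on $u\in{\cal E}$, and show that they force $u=0$.

\medskip\noindent{\it Step 1: the scale.} Let $\ell_j=J^{6j}$ for $0\le j\le J$. For $y\in\{0,\ell_J/2\}^n$, let $A_j^y$ be the operator that averages over the cubes of the grid $y+\ell_j\Z^n$. For fixed $y$ these grids are nested, so
$$\sum_{j=0}^{J-1}\|A_j^yV_1-A_{j+1}^yV_1\|_2^2\le\|V_1\|_2^2\le|D| .$$
Hence there is a $j<J$ for which
\begin{equation}\label{pigeon}
\sum_y\|A_j^yV_1-A_{j+1}^yV_1\|_2^2\le2^n|D|/J .
\end{equation}
We fix this $j$, and set
$$\ell=\ell_j,\qquad\tau=J^5\ell,\qquad T=J\tau=\ell_{j+1},\qquad R=T^6 .$$
Then $R\le J^{36J}\le L$ and $\tau R\le J^{42J}$. In particular, $\eps e^{\tau R}\le1/J$.

Let ${\cal Q}$ consist of the open cubes of the $2^n$ grids $y+T\Z^n$. Since $\ell_J/T$ is odd, these are all the axis-parallel cubes of side $T$ with vertices in $\frac T2\Z^n$. So there are real functions $\chi_Q\in C_0^\infty(Q)$ with
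$$\sum_{Q\in{\cal Q}}\chi_Q^2=1,\qquad|\nabla\chi_Q|\le C/T,\qquad|\Delta\chi_Q|\le C/T^2 .$$
On a cube $Q\subset D$ of the grid $y+T\Z^n$ we write $V=c_Q+F_Q+G_Q$, where
$$c_Q=A_{j+1}^yV_1,\qquad F_Q=V_1-A_j^yV_1,\qquad G_Q=A_j^yV_1-A_{j+1}^yV_1+V_2 .$$
We set $F_Q=G_Q=0$ outside $Q$. Here $c_Q$ is a constant in $[-1,1]$, $|F_Q|\le2$, and $F_Q$ has mean zero on each cube of the grid $y+\ell\Z^n$. Since $\frac n2\le2$, H\"older's inequality and \eqref{pigeon} give
\begin{equation}\label{sumG}
\sum_{Q\subset D}\int|G_Q|^{n/2}dx\le CM .
\end{equation}

\medskip\noindent{\it Step 2: the weight.} By Lemma \ref{average}, we can choose a unit vector $\nu$ so that
\begin{equation}\label{sumF}
J^3\sum_{Q\subset D}\int_{|\nu\cdot\eta|\le J/\tau}|\hat F_Q|^2d\eta\le CJ^3\,\frac{J\ell}{\tau}\,|D|=\frac{C|D|}J\le CM .
\end{equation}
Let
$$\phi(x)=\tau\,{\rm dist}(\nu\cdot x,\,2R\Z).$$
Then $0\le\phi\le\tau R$, and $\nabla\phi=\pm\tau\nu$ between consecutive hyperplanes $\nu\cdot x\in R\Z$.

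Call $Q\in{\cal Q}$ {\it good} if it lies in $D$ and meets none of these hyperplanes. Let $Z$ be the set of points of $D$ that lie in some cube of ${\cal Q}$ which is not good. Every point of $Z$ is within $2T$ of $\partial D$, or of one of at most $CL/R$ hyperplanes. So $Z$ is covered by at most
\begin{equation}\label{cover}
C\tau^nT|D|/R\le C|D|/J\le CM
\end{equation}
closed cubes of the grid $\tau^{-1}\Z^n$.

\medskip\noindent{\it Step 3: the conditions.} For $u\in{\cal E}$, let $w=e^\phi u$ and $h=e^\phi(-\Delta-V)u$. Then
\begin{equation}\label{h}
\|h\|_2\le\eps e^{\tau R}\|u\|_2\le J^{-1}\|w\|_2 .
\end{equation}
We impose three families of linear conditions.
\begin{itemize}
\item[i)] The function $w$ is orthogonal to the negative spectral subspace of $-\Delta-2|V_2|$ on $\R^n$. Thus $\int|V_2||w|^2\le\frac12\|\nabla w\|_2^2$.
\item[ii)] The function $w$ has mean zero on each of the cubes counted in \eqref{cover}.
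\item[iii)] For each good $Q$, the function $\chi_Qw$ lies in the subspace of Lemma \ref{local} for $c_Q$, $F_Q$, $G_Q$ and the direction $\nabla\phi/\tau=\pm\nu$.
\end{itemize}
By the CLR inequality, i) consists of at most $CM$ conditions. The same is true of ii) by \eqref{cover}, and of iii) by \eqref{codim}, \eqref{sumG} and \eqref{sumF}.

\medskip\noindent{\it Step 4: the conclusion.} Suppose that $u$ satisfies all these conditions. By Green's identity (Lemma \ref{green}), \eqref{h} and i),
$$\|\nabla w\|_2^2\le(\tau^2+2)\|w\|_2^2+\frac12\|\nabla w\|_2^2 .$$
So $\|\nabla w\|_2\le2\tau\|w\|_2$. By ii) and Poincar\'e's inequality,
$$\int_Z|w|^2dx\le\frac{\|\nabla w\|_2^2}{\pi^2\tau^2}\le\frac12\|w\|_2^2 .$$
Let $Q$ be good, and let $P_Q$ be the operator \eqref{P} used in iii). On $Q$ we have $(P_Q-F_Q-G_Q)w=h$. Hence $(P_Q-F_Q-G_Q)(\chi_Qw)=f_Q$ on $\R^n$, with
$$f_Q=\chi_Qh-2\nabla\chi_Q\cdot\nabla w-(\Delta\chi_Q)w+2(\nabla\phi\cdot\nabla\chi_Q)w .$$
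Each point lies in at most $2^n$ cubes, and $\tau/T=1/J$. It follows that $\sum\|f_Q\|_2^2\le CJ^{-2}\|w\|_2^2$. By Lemma \ref{local},
$$\frac12\|w\|_2^2\le\int_{D\setminus Z}|w|^2dx\le\sum_{Q\ {\rm good}}\|\chi_Qw\|_2^2\le4J\sum_{Q\ {\rm good}}\|f_Q\|_2^2\le\frac CJ\|w\|_2^2 .$$
If $J_0$ is large enough, this forces $w=0$. Thus $\dim{\cal E}\le CM$. \eop

\section{Continuity results in every dimension}

In this section $|V|\le K$. Constants may depend on $n$, on the law of $V$, and on bounds for $|\lambda|$ and $|E|$.

\subsection{Varying the coupling constant}

We prove Theorem \ref{coupling}. If $\Phi\not\equiv-\infty$ is plurisubharmonic on $\C^2$, its {\it Lelong number} at $a$ is
$$\gamma(a)=\lim_{r\to0}\frac{\sup_{|z-a|\le r}\Phi(z)}{\log r}\ge0 .$$
Siu's theorem \cite{Siu} states that $\{\gamma\ge c\}$ is a closed analytic subset of $\C^2$ for every $c>0$.

Let $\Gamma=(1-\Delta)^{-1}$ on $D_L$, with Dirichlet conditions. For a bounded operator $B$ on $L^2(D_L)$, let
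\begin{equation}\label{det}
d_L(B)={\det}_n\big(1-(B+1)\Gamma\big)={\det}_n\big((-\Delta-B)\Gamma\big),
\end{equation}
where $\det_n$ is the regularized determinant of \cite[Chapter 9]{S2}. It is analytic in $B$, and it vanishes exactly when $-\Delta-B$ has a nontrivial kernel. Since ${\rm tr}\,\Gamma^n\le CL^n$, Theorem 9.2 of \cite{S2} gives
\begin{equation}\label{detbound}
\log|d_L(B)|\le C(1+\|B\|)^nL^n .
\end{equation}
So the functions
$$\Phi_L(\lambda,E)=L^{-n}\,\Ex\log|d_L(\lambda V+E)|$$
are plurisubharmonic on $\C^2$ and locally uniformly bounded above. Also, $\Phi_L(0,-1)=0$. By \cite[Theorem 4.1.9]{H}, a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\Phi$, and along this subsequence $\limsup\Phi_L\le\Phi$ at every point. Fix $c>0$, and let $X=\{\gamma\ge c\}$ for this $\Phi$. We record three properties of $X$.

\medskip\noindent a) {\it If $k_{\lambda_0}(E_0+)-k_{\lambda_0}(E_0-)\ge c$, then $(\lambda_0,E_0)\in X$.}

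For every $r>0$, \eqref{ids} gives
$$\liminf_{L\to\infty}L^{-n}\,\Ex N\big(\lambda_0V,D_L,[E_0-r,E_0+r]\big)\ge c .$$
Let $r$ be small. By Lemma \ref{schwarz}, $\Phi\le c\log r+C$ almost everywhere on the bidisc $|\lambda-\lambda_0|<r$, $|E-E_0|<r$, with $C$ independent of $r$. By the sub-mean value property, this holds everywhere on the bidisc. So $\gamma(\lambda_0,E_0)\ge c$.

\medskip\noindent b) {\it On $X$ we have $|{\rm Im}\,E|\le K|{\rm Im}\,\lambda|$.}

On the open set where this fails, ${\rm Im}\int(\lambda V+E)|u|^2\ne0$ for every $u\ne0$. So $d_L(\lambda V+E)$ has no zeros there. Hence the $\Phi_L$, and their limit $\Phi$, are harmonic there, and $\gamma=0$.

\medskip\noindent c) {\it The set $X$ does not meet the line $\lambda=0$.}

Let $e(z)=(1-z)\exp\big(\sum_{j=1}^{n-1}z^j/j\big)$. If $E$ is not real, $\Phi_L(0,E)$ is a Riemann sum, and it converges to
$$(2\pi)^{-n}\int_{\R^n}\log\Big|e\Big(\frac{E+1}{1+|\xi|^2}\Big)\Big|\,d\xi .$$
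The integrand is $O(|\xi|^{-2n})$ at infinity, and $\log\big||\xi|^2-E\big|$ is locally integrable, uniformly for bounded $E$. So $\Phi(0,E)$ is bounded below on every bounded set of nonreal $E$. This implies $\gamma(0,E)=0$ for all $E\in\C$.

\medskip
By Siu's theorem, $X$ consists of isolated points and a closed analytic curve $Y$, which may be empty. In view of a), it is enough to show that $Y$ has no point with $\lambda$ real.

Let $(\lambda_1,E_1)$ be such a point. By b), $E_1$ is real, and no branch of $Y$ at this point lies in the line $\lambda=\lambda_1$. So each branch has a Puiseux parametrization
$$\lambda=\lambda_1+t^q,\qquad E=E_1+\sum_{j\ge1}a_jt^j .$$
By b), $E$ is real whenever $t^q$ is real. Hence $a_j$ and $a_je^{i\pi j/q}$ are both real, and $a_j=0$ unless $q$ divides $j$. (This is Rellich's argument from perturbation theory.) Thus, near any point with $\lambda$ real, $Y$ is a finite union of graphs $E=g(\lambda)$, where $g$ is holomorphic and real for real $\lambda$. Using b) once more, $|g'|\le K$ on the real axis.

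Continue one such $g$ analytically along the real axis, with its graph in $Y$, to a maximal open interval. At a finite endpoint, $g$ has a limit because it is Lipschitz. The limiting point lies in $Y$. Near it, $g$ must agree with one of the finitely many local graphs, and so $g$ can be continued further. Hence the interval is all of $\R$, and $(0,g(0))\in X$. This contradicts c). \eop

\subsection{Anderson potentials}

We prove Theorem \ref{anderson}, using the following result of Naki\'c, T\"aufer, Tautenhahn and Veseli\'c \cite{NTTV}. Let $L/r$ be an odd integer, and divide $D_L$ into cubes of side $r$. Let $S$ be a union of balls of radius $\sigma<r/2$, one inside each cube. If $u$ is a combination of eigenfunctions of \eqref{Sch} with eigenvalues at most $b$, where $b\ge0$, then
\begin{equation}\label{uc}
\int_S|u|^2dx\ge(\sigma/r)^{C_n(1+r^{4/3}\|V\|_\infty^{2/3}+r\sqrt b)}\int_{D_L}|u|^2dx .
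\end{equation}

Let $m$ be a large odd integer, and set
$$r=m^6,\qquad s=m^9,\qquad L=m^{10},\qquad\theta=m^{-11n/2},\qquad\delta=C_1e^{-s},$$
where $C_1$ is the constant of Lemma \ref{subdivide} for the potential $V+E$.

Write $\omega_z=g(U_z)$, where $g$ is nondecreasing and the $U_z$ are independent and uniform on $(0,1)$. Since $\omega_z$ is not constant, $g(1-q)>g(q)$ for some $0<q<\frac12$. Independently for each $z$ with $U_z<q$, we {\it raise} the site $z$ with probability $\theta$, by replacing $U_z$ with $U_z+1-q$. Let $V'$ be the resulting potential.

Each new variable has density $1-\theta$ on $(0,q)$, density $1+\theta$ on $(1-q,1)$, and density $1$ elsewhere. At most $CL^n$ sites affect $D_L$. By the Cauchy-Schwarz inequality, the laws of $V$ and $V'$ on $D_L$ differ in total variation by at most
$$\big((1+2q\theta^2)^{CL^n}-1\big)^{1/2}\le Cm^{-n/2}\le C/m .$$
Each of the eigenvalue counts below is at most $CL^n$. So
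\begin{equation}\label{tv}
\Ex N\big(V,D_L,(-\infty,E+\delta]\big)\le\Ex N\big(V',D_L,(-\infty,E+\delta]\big)+CL^n/m .
\end{equation}

Let $B_0$ be a ball on which $f$ has a positive lower bound. Each cube of side $r$ contains $z+B_0$ for at least $r^n/2$ sites $z$. The probability that some cube has no raised site of this kind is at most
$$m^{4n}\exp(-qm^{n/2}/2)\le C/m .$$
Outside that event, $V-V'\ge c_0{\bf 1}_S$, with $c_0>0$ fixed and $S$ as in \eqref{uc}. Apply \eqref{uc} to the spectral subspace of $-\Delta-V'$ for $(-\infty,E+\delta]$. On this subspace, the Rayleigh quotient of $-\Delta-V$ is at most
$$E+\delta-c_0\exp(-Cm^8\log m)<E-\delta .$$
By the min-max principle,
$$N\big(V',D_L,(-\infty,E+\delta]\big)\le N\big(V,D_L,(-\infty,E-\delta)\big).$$
Together with \eqref{tv}, this gives $\Ex N(V,D_L,[E-\delta,E+\delta])\le CL^n/m$. By Lemma \ref{subdivide} and stationarity,
$$k(E+e^{-m^9})-k(E-e^{-m^9})\le C/m+Cs/L\le C/m .$$
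Finally, take the largest odd $m$ with $e^{-m^9}\ge\eps$. \eop

\section{Appendix}

Here we prove the four lemmas used above. They are variants of standard facts.

\subsection{Green's identity with a weight}

The first identity is familiar from Agmon's decay estimates \cite{A}.

\begin{Lemma}\label{green}
Let $V$ be bounded, or let $n\ge3$ and $V\in L^{n/2}(D)$. Let $u\in W^{1,2}_0(D)$ with $(-\Delta-V)u\in L^2(D)$, and let $\phi$ be real and Lipschitz. Put $w=e^\phi u$ and $h=e^\phi(-\Delta-V)u$. Then
$$\int_D|\nabla w|^2dx=\int_D(|\nabla\phi|^2+V)|w|^2dx+{\rm Re}\int_Dh\,\ov w\,dx .$$
\end{Lemma}

\pf By density and Sobolev's inequality, we may test the equation for $u$ with $e^{2\phi}\ov u\in W^{1,2}_0(D)$. Take real parts, and use
$${\rm Re}\,\nabla u\cdot\nabla(e^{2\phi}\ov u)=|\nabla w|^2-|\nabla\phi|^2|w|^2 .\quad\Box$$

\subsection{Averaging over directions}

\begin{Lemma}\label{average}
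Let $n\ge3$, and let $F\in L^2(\R^n)$ have mean zero on each cube of a grid of side $\ell$. If $d\nu$ is normalized surface measure, then for $t>0$
$$\int_{S^{n-1}}\int_{|\nu\cdot\eta|\le t}|\hat F(\eta)|^2d\eta\,d\nu\le C\,t\,\ell\,\|F\|_2^2 .$$
\end{Lemma}

\pf Poincar\'e's inequality on each cube gives $|\int F\psi|\le\ell\|F\|_2\|\nabla\psi\|_2$ for all $\psi\in W^{1,2}(\R^n)$. By duality, $\||\eta|^{-1}\hat F\|_2\le\ell\|F\|_2$. For fixed $\eta$, the set of $\nu$ with $|\nu\cdot\eta|\le t$ has measure at most $Ct/|\eta|$. So the double integral is at most $Ct\int|\eta|^{-1}|\hat F|^2$, and the Cauchy-Schwarz inequality finishes the proof. \eop

\subsection{Clusters of eigenvalues and the determinant}

\begin{Lemma}\label{schwarz}
Let $|V|\le K$, let $\lambda_0$ and $E_0$ be real, and let $0<(K+2)r<1$. Put $M=N(\lambda_0V,D_L,[E_0-r,E_0+r])$. For complex $\lambda$ and $E$ with $|\lambda-\lambda_0|\le r$ and $|E-E_0|\le r$,
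$$\log|d_L(\lambda V+E)|\le M\log\big((K+2)r\big)+CL^n,$$
where $C$ depends only on $n$, $K$, $\lambda_0$ and $E_0$.
\end{Lemma}

\pf Let $B_0=\lambda_0V+E_0$, and let $\Pi$ be the spectral projection of $-\Delta-B_0$ for $[-r,r]$. Put
$$A=(-\Delta-B_0)\Pi,\qquad B_1=\lambda V+E-B_0-A .$$
Then $\|A\|\le r$ and $\|B_1\|\le(K+2)r$. Consider the entire function $z\mapsto\det_nT(z)$, where
$$T(z)=(-\Delta-B_0-A-zB_1)\Gamma .$$
Its value at $z=1$ is $d_L(\lambda V+E)$. By \eqref{detbound}, it is bounded by $e^{CL^n}$ on the disc $|z|\le((K+2)r)^{-1}$.

The kernel of $T(0)$ has dimension $M$. If $\Pi'$ is the orthogonal projection onto this kernel, then
$$T(z)=\big(T(z)(1-\Pi')-B_1\Gamma\Pi'\big)\,(1-\Pi'+z\Pi').$$
The determinant $\det_n$ is multiplicative up to a nonvanishing analytic factor. So $\det_nT(z)$ vanishes to order at least $M$ at $z=0$, and the result follows from the Schwarz lemma. \eop

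\subsection{Subdividing a cube}

\begin{Lemma}\label{subdivide}
Let $|V|\le K$, and let the cube $D$ be divided into cubes $Q$ of side $L$. There are constants $C_1$ and $s_0$, depending only on $n$ and $K$, such that for $s_0\le s\le L$,
$$N\big(V,D,[-e^{-s},e^{-s}]\big)\le\sum_QN\big(V,Q,[-C_1e^{-s},C_1e^{-s}]\big)+C_1|D|\,s/L .$$
\end{Lemma}

\pf Let $\Sigma$ be the union of the boundaries of the cubes $Q$, and let $\phi=(s-{\rm dist}(x,\Sigma))_+$. Let $u$ be in the spectral subspace for $[-e^{-s},e^{-s}]$, and put $w=e^\phi u$. By Lemma \ref{green}, $\|\nabla w\|_2^2\le(K+2)\|w\|_2^2$.

The set $\{\phi>0\}$ is covered by at most $C|D|s/L$ cubes of a grid of side $(K+2)^{-1/2}$. We require $w$ to have mean zero on each of them. By Poincar\'e's inequality, $\int_{\{\phi>0\}}|w|^2\le\frac12\|w\|_2^2$, and so $\|w\|_2^2\le2\|u\|_2^2$. It follows that, on the unit neighborhood of $\Sigma$, the $L^2$ norms of $u$ and $\nabla u$ are at most $Ce^{-s}\|u\|_2$.

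Choose a smooth $\chi$ that vanishes near $\Sigma$ and equals $1$ outside that neighborhood, with $\|\chi\|_{C^2}\le C$. Then $\chi u$ lies in the domain of the direct sum of the Dirichlet operators on the cubes $Q$. For large $s$,
$$\|\chi u\|_2\ge\tfrac12\|u\|_2,\qquad\|(-\Delta-V)(\chi u)\|_2\le C_1e^{-s}\|\chi u\|_2 .$$
By the spectral theorem, the dimension of the space of such $u$ is at most the sum in the statement. \eop

\end{document}
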